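\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\HF{\mathrm{HF}}
\def\Hy{\mathrm{H}}
\def\cA{\mathcal{A}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\bT{\mathbb{T}}
\def\ft{\mathfrak{t}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{\bf The Energy of Two-dimensional Atoms\\ up to the Correlation Term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the ground state energy of a large neutral atom in the plane, with interaction $1/|x|$, up to a vanishing error per electron. It equals
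$-\frac12Z^2\ln Z+c_2Z^2-c^{\rm D}Z^{3/2}+\frac1{24}Z\ln Z+c_1Z+o(Z)$,
and we give formulas for all coefficients. The last term lies beyond Hartree-Fock theory. We show that the Hartree-Fock energy exceeds the true one by $c^{\rm corr}Z+o(Z)$, where $c^{\rm corr}\approx0.0391$ is the second-order constant of the two-dimensional electron gas. We also find the second term of the ground state density.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $N$ spinless electrons move in a plane that contains a fixed nucleus of charge $Z$, and let all charges interact by the physical Coulomb law. In atomic units the Hamiltonian is
\[
H_{N,Z}=\sum_{i=1}^N\Big(-\frac12\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\qquad\text{on }\textstyle\bigwedge^NL^2(\R^2).
\]
Let $E(N,Z)$ be the infimum of its spectrum, and $E^{\HF}(N,Z)$ the infimum of its expectation over Slater determinants. Nam, Portmann and Solovej \cite[Theorem 1]{NPS} proved that for $N/Z\to\lambda$
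\begin{equation}\label{eq:NPS}
E(N,Z)=-\tfrac12Z^2\ln Z+\big(E^{\rm TF}(\lambda)+\tfrac12c^{\Hy}\big)Z^2+o(Z^2).
\end{equation}
Here $E^{\rm TF}$ is a renormalized Thomas-Fermi (TF) energy, $c^\Hy=1-3\ln2-2\gamma_E$, and $\gamma_E$ is Euler's constant. They conjectured a next term of order $Z^{3/2}$. We have found no sharper result in the literature. In this article we compute three more terms for neutral atoms. This reaches the order at which correlations between the electrons appear.

Four constants are needed. The first two come from TF theory. Put
\[
V(x)=\int_0^\infty\frac{te^{-t}\,dt}{(|x|^2+t^2)^{3/2}},\qquad \phi=\frac2\pi\sqrt{2V},\qquad V_1=\phi-\frac1{2\pi}V*\phi .
\]
These are the neutral TF potential, its exchange potential, and the screened exchange potential. Let
\[
c^{\rm D}=\frac1{3\pi^2}\int_{\R^2}(2V)^{3/2},\qquad c^{\rm resp}=\frac1{4\pi}\int_{\R^2}\phi V_1 .
\]

The third constant comes from hydrogen. Let $P^\Hy$ project onto the bound states of $-\frac12\Delta-|x|^{-1}$, and put
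\[
\sigma^\Hy(x)=P^\Hy(x,x)-\frac1{2\pi|x|},\qquad \xi^\Hy(x)=\frac12\int\frac{|P^\Hy(x,y)|^2}{|x-y|}\,dy .
\]
Fix a smooth radial function $0\le\theta\le1$ with $\theta=1$ for $|x|\le1$ and $\theta=0$ for $|x|\ge2$. Write $\theta_s=\theta(\cdot/s)$ and $D(f)=\frac12\iint f(x)f(y)|x-y|^{-1}dx\,dy$. We shall see that the following limit exists and is independent of $\theta$:
\[
c^{\rm core}=\lim_{\Lambda\to\infty}\Big\{D(\theta_\Lambda\sigma^\Hy)-\int\theta_\Lambda\Big[\Big(\ln\frac{|x|}2+\gamma_E\Big)\sigma^\Hy+\xi^\Hy-\frac{(2/|x|)^{3/2}}{3\pi^2}\Big]dx\Big\}.
\]

The fourth constant comes from the electron gas:
\begin{equation}\label{eq:ccorr}
c^{\rm corr}=\frac1{8\pi^3}\int_{\substack{|p|,|p'|<1\\|p+q|,|p'-q|>1}}\frac1{|q|}\Big(\frac1{|q|}-\frac1{|q+p-p'|}\Big)\frac{dp\,dp'\,dq}{q\cdot(q+p-p')}.
\end{equation}

\begin{theorem}[Ground state energy]\label{thm:main}
If $Z\to\infty$ and $N=Z+O(\sqrt Z)$, then
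\begin{align*}
E(N,Z)={}&-\tfrac12Z^2\ln Z+\big(E^{\rm TF}(1)+\tfrac12c^\Hy\big)Z^2-c^{\rm D}Z^{3/2}\\
&+\tfrac1{24}Z\ln Z+\big(c^{\rm core}-c^{\rm resp}-c^{\rm corr}\big)Z+o(Z).
\end{align*}
\end{theorem}

\begin{theorem}[Correlation energy]\label{thm:corr}
In the same limit,
\[
E^\HF(N,Z)-E(N,Z)=c^{\rm corr}Z+o(Z).
\]
\end{theorem}

\begin{remark}
The integral \eqref{eq:ccorr} is known from formal perturbation theory for the spin-polarized electron gas \cite{RK}. Its value, which we do not use, is $\frac12(1-\ln2)-\beta_D(2)+8\pi^{-2}\beta_D(4)\approx0.0391$, where $\beta_D$ is Dirichlet's beta function \cite{LG}.
\end{remark}

\begin{theorem}[Ground state density]\label{thm:density}
In the same limit, let $\Psi$ be normalized with energy $E(N,Z)+o(Z)$, and let $\rho_\Psi$ be its density. Then for every $f\in C_c^\infty(\R^2)$
\[
2\pi\int f\rho_\Psi=Z\int fV+Z^{1/2}\int fV_1+o(Z^{1/2}).
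\]
\end{theorem}

For three-dimensional atoms, Fefferman and Seco \cite{FS94} carried the expansion to the exchange term of order $Z^{5/3}$. Bach \cite{Ba} and Graf and Solovej \cite{GS} bounded the error of Hartree-Fock theory by $O(Z^{5/3-\delta})$. Physical arguments give a correlation energy of order $Z\ln Z$ for such atoms \cite{KR,BCGP}, and of order $N$ for planar quantum dots \cite{KR}.

The proofs of correlation energy asymptotics for dense Fermi systems that we found in the literature concern translation invariant gases. They include the mean-field regime on a torus, in three dimensions \cite{HPR,BNPSS,CHN} and in two \cite{CL}, and an upper bound in the thermodynamic limit \cite{BLPS}. The assumptions of \cite{CL} exclude the interaction $1/|x|$. For an atom there is no momentum conservation and no known gap at the Fermi level, and the density ranges from $Z^2$ down to zero.

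Each new term has its own origin. The bulk of the electrons, at distances of order $1$, gives the Dirac exchange energy $-c^{\rm D}Z^{3/2}$. The density adjusts to the exchange potential and thereby gains $c^{\rm resp}Z$. Pairs of bulk electrons at mutual distance $Z^{-1/2}$ gain $c^{\rm corr}Z$ by avoiding each other. Finally, the core of size $Z^{-1}$ holds $1/24$ of an electron more than TF theory predicts. This charge feels the potential $Z\ln Z$ of the other electrons, which explains the logarithmic term.

The proof has a one-body and a many-body part. In the first we compute the energy of one explicit Slater determinant. We use a multiscale analysis \cite{IS} and compare with hydrogen near the nucleus, as in \cite{SS,NPS}. The standard semiclassical remainders are too large for our purpose. In the bulk we improve them by the argument of Duistermaat and Guillemin \cite{DG}, for which we prove the planar analogue of the aperiodicity property in \cite{FS93}. Near the nucleus we use Ivrii's idea \cite{Iv} of following each orbit in the time direction in which it escapes.

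In the second part we expand $H_{N,Z}$ around this determinant, treating each length scale of the interaction separately. We complete squares in order to absorb the cubic terms and to extract the correlation energy. This idea is taken from \cite{CHN}; see also \cite{GHNS}. In place of translation invariance we use a pointwise bound on the density of states, which holds up to the nucleus. In place of a gap we set aside the states in a narrow, position dependent energy window. The upper bound uses a coupled cluster state.

Section~\ref{sec:prelim} collects general tools. Section~\ref{sec:TF} introduces the mean-field operator, and Section~\ref{sec:semi} contains its semiclassical analysis. The many-body estimates are in Section~\ref{sec:many}, and Section~\ref{sec:proofs} combines the results. Three lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the Coulomb Potential}

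Throughout, $Z$ is large, and the constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ are independent of $Z$. A number is \emph{dyadic} if it lies in $2^{\mathbb Z}$. We put $\psi_s=\theta_s-\theta_{s/2}$, $\ev x=(1+|x|^2)^{1/2}$ and $|\nabla|=\sqrt{-\Delta}$. For an operator $M$, $\|M\|_1$ and $\|M\|_2$ are the trace and Hilbert-Schmidt norms, and $\rho_M$ is the diagonal of the kernel.

The kernel of $1(|\nabla|<\kappa)$ is $P^0_\kappa(x-y)$, where $P^0_\kappa(x)=\kappa J_1(\kappa|x|)/(2\pi|x|)$. It satisfies $|P^0_\kappa|\lesssim\kappa^2\ev{\kappa x}^{-3/2}$, $\partial_\kappa P^0_\kappa=\kappa J_0(\kappa|x|)/2\pi$, and
\begin{equation}\label{eq:bessel}
\frac12\int\frac{P^0_\kappa(x)^2}{|x|}dx=\frac{\kappa^3}{3\pi^2},\qquad\int\frac{P^0_\kappa(x)J_0(\kappa|x|)}{|x|}dx=\frac{2\kappa}\pi .
\end{equation}

Let $\chi=\chi_{r,z}=\theta_{r/2}(\cdot-z)$, which is supported in the disc $B(z,r)$. By scaling we have a decomposition of Fefferman-de la Llave type \cite{FL}, with some $c_0>0$:
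\begin{equation}\label{eq:FL}
\frac1{|x-y|}=\int\chi(x)\chi(y)\,d\nu,\qquad d\nu=c_0r^{-4}\,dr\,dz .
\end{equation}

\subsection{Two Auxiliary Lemmas}

Both lemmas are proved in the Appendix. The first is a local form of the Morrey-Campanato estimate of Perthame and Vega \cite{PV}.

\begin{lemma}[Helmholtz estimate]\label{le:helm}
Let $B=B(y,\varrho)$ and $\kappa\varrho\gtrsim1$. Let $n\asymp\kappa^2$ and $|\nabla n|\lesssim\kappa^2/\varrho$ on $B$. Then for $v\in H^2(B)$ and $0<r\le\varrho/2$,
\[
|v(y)|^2+\frac\kappa r\int_{B(y,r)}|v|^2\lesssim\frac\kappa\varrho\int_B|v|^2+\frac\varrho\kappa\int_B|(\Delta+n)v|^2 .
\]
\end{lemma}

\begin{lemma}[Excess charge of the core]\label{le:24}
$\lim_{\lambda\to0^+}\int e^{-\lambda|x|}\sigma^\Hy(x)\,dx=\frac1{24}$.
\end{lemma}

\subsection{Local Semiclassics}\label{sec:tools}

Let $H=-\frac12\hbar^2\Delta-A\ge-C\hbar^{-C}$ be self-adjoint on $L^2(\R^2)$. Suppose that on a bounded open set $\mathcal O$ we have $A\ge c$ and $A=\tilde A$, where $\tilde A$ is smooth and constant near infinity. Let $\tilde H$ be the operator with potential $\tilde A$. Symbols $b(x,p)$ have their $x$-support in a fixed compact subset of $\mathcal O$. By $\Op(b)$ we mean the Weyl quantization, multiplied on both sides by a cutoff to a slightly larger set. An operator is \emph{negligible} if its trace norm is $O(\hbar^\infty)$.

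We use the following standard facts, with a small $t_0>0$. They are uniform when $\tilde A$ varies in a bounded set, and each estimate involves finitely many derivatives of $b$.

\begin{itemize}
\item[(S1)] Let $\vartheta\in C_c^\infty(\mathcal O)$ and $\varphi\in C_c^\infty(\R)$. Then $\vartheta(\varphi(H)-\varphi(\tilde H))$ and $\vartheta1(H\le-\sup\tilde A-1)$ are negligible. The operator $\varphi(\tilde H)$ is pseudodifferential. Its full symbol is $\varphi(\frac12p^2-\tilde A)$ wherever this function is locally constant.
\item[(S2)] If the classical orbits from the compact set $\supp b$ stay over $\mathcal O$ up to a bounded time $t$, then $(e^{-itH/\hbar}-e^{-it\tilde H/\hbar})\Op(b)$ is negligible. So is $\Op(b')e^{-itH/\hbar}\Op(b)$, if $b'$ vanishes near the end points of the orbits.
\item[(S3)] If $\hat g\in C_c^\infty(-t_0,t_0)$, then $\hbar\Tr\Op(b)g(H/\hbar)=(2\pi)^{-2}\int g\iint b\,\delta(\frac12p^2-A)+o(1)$.
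\item[(S4)] For each $n$, for $0<|t|\le t_0$ and bounded $x,y$,
\[
e^{-it\tilde H/\hbar}(x,y)=\frac1{2\pi i\hbar t}\exp\Big[\frac i\hbar\Big(\frac{|x-y|^2}{2t}+t\omega\Big)\Big]\big(a+O(|\hbar t|^n)\big).
\]
Here $\omega$ and $a$ are smooth in $(t,x,y)$, also at $t=0$, uniformly in $\hbar$. We have $\omega=\bar A+O(t^2)$, where $\bar A$ is the mean of $\tilde A$ over the segment $[x,y]$. Moreover $a=1+O(t^2)$, and $a=1-\frac1{12}t^2\Delta\tilde A(x)+O(t^3)$ for $x=y$.
\end{itemize}

For (S1)--(S3) see \cite{DS,Zw}, and \cite{So} for operators that are regular only locally. Fact (S4) is the Van Vleck parametrix \cite{Fu}. For functions of $H$ and $\tilde H$, local elliptic regularity turns negligible differences into kernels of size $O(\hbar^\infty)$.

Let $f_0(\lambda)=1(\lambda<0)$ and $f_1(\lambda)=\lambda f_0(\lambda)$. Fix an even $\zeta\in C_c^\infty(-t_0,t_0)$ equal to $1$ near $0$. We smooth $f_j$ on the energy scale $E$ by
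\begin{equation}\label{eq:smooth}
f_0^E(\lambda)=\frac1{2\pi i}\int\frac{\zeta(t)e^{-it\lambda/E}}{t-i0}dt,\qquad f_1^E(\lambda)=\frac E{2\pi}\int\frac{\zeta(t)e^{-it\lambda/E}}{(t-i0)^2}dt .
\end{equation}
Then $f_j-f_j^E=E^jg_j(\cdot/E)$, where $g_j$ is bounded and rapidly decreasing.

\begin{lemma}[Smoothed kernels]\label{le:smooth}
For $x$ in a compact subset of $\mathcal O$ and $|x-y|\le c$,
\begin{gather*}
f_0^\hbar(H)(x,x)=\frac{A}{2\pi\hbar^2}+O(\hbar^\infty),\qquad f_1^\hbar(H)(x,x)=-\frac{A^2}{4\pi\hbar^2}-\frac{\Delta A}{24\pi}+O(\hbar^\infty),\\
f_0^\hbar(H)(x,y)=P^0_\kappa(x-y)+O\big(\hbar^{-2}(|x-y|+\hbar^{0.9})^2\big),\qquad\kappa=\hbar^{-1}\sqrt{2A(\tfrac{x+y}2)}.
\end{gather*}
\end{lemma}

\begin{proof}
By (S1) and (S2) we may replace $H$ by $\tilde H$. Insert (S4) into \eqref{eq:smooth}. The singularity at $t=0$ is a boundary value from $\operatorname{Im}t<0$. Indeed, by the Dyson series, the ratio of the propagator to the free one is holomorphic there and smooth up to the real axis.

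For $x=y$ the phase $t\omega$ has positive derivative. We take it as the variable of integration, and find that the integral is $2\pi i$ times its formal residue at $t=0$, up to $O(\hbar^\infty)$. This gives the first two formulas.

In general let $\tau=C|x-y|+\hbar^{0.9}$. For $|t|\ge\tau$ the phase has derivative at least $c$, so integration by parts restricts $t$ to $|t|\le2\tau$. The same holds for the exact projection with the constant potential $\bar A$. The two integrands differ by at most $C\hbar^{-1}t^{-2}(|t|^3/\hbar+t^2)$, whose integral is $O(\hbar^{-2}\tau^2)$. Finally, $\bar A=A(\frac{x+y}2)+O(|x-y|^2)$.
\end{proof}

\section{Thomas-Fermi Theory}\label{sec:TF}

\subsection{The Neutral Atom}

For a neutral atom the TF equation of \cite{NPS} is linear. Its solution $V$ is the screened Coulomb potential of the planar electron gas \cite{St}. The next lemma is proved in the Appendix.

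\begin{lemma}[TF potential]\label{le:TF}
Write $r=|x|$.
\begin{itemize}
\item[(i)] $\int V=2\pi$, \ $V+\frac1{2\pi}V*|x|^{-1}=|x|^{-1}$ and $V_1+\frac1{2\pi}V_1*|x|^{-1}=\phi$. The function $\phi-V_1$ is bounded.
\item[(ii)] $V\asymp r^{-1}\ev r^{-2}$ and $V_1=O(r^{-1/2}\ev r^{-2})$. For $r\le1$, $V=r^{-1}+\ln(r/2)+\gamma_E+O(r)$. The upper bounds are preserved by all powers of $r\partial_r$.
\item[(iii)] On the surface $\frac12p^2=V(x)$, the periodic orbits of $\frac12p^2-V$ have Liouville measure zero.
\end{itemize}
\end{lemma}

\begin{definition}[Mean-field operator]
Let $U_*=ZV+Z^{1/2}V_1$ and $\rho_*=U_*/2\pi$. Fix dyadic lengths $s_1\asymp Z^{-19/20}$, $s_0\asymp Z^{-3/5}$ and $L\asymp Z^{2/5}$. Put
\[
\tilde U=U_*+\theta_{s_0}\Big(\frac Z{|x|}-U_*\Big),\qquad U=\begin{cases}\tilde U,&|x|\le L,\\-ZL^{-3},&|x|>L,\end{cases}\qquad h=-\frac12\Delta-U .
\]
Let $P=1(h<0)$, which has finite rank and a real kernel. Let $Q=1-P$ and $\rho=\rho_P$.
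\end{definition}

Thus $U=Z/|x|$ for $|x|\le s_0$, $U\asymp ZV$ for $|x|\le L$, and $h\ge-CZ^2$. By Lemma~\ref{le:TF},
\begin{gather}
\Phi:=U-\frac Z{|x|}+\rho_**|x|^{-1}=U-U_*+Z^{1/2}\phi,\label{eq:Phi}\\
|\tilde U-U_*|\lesssim\theta_{s_0}\big(Z\,|\ln|x||+Z^{1/2}|x|^{-1/2}\big).\label{eq:inner}
\end{gather}
At distance $s$ from the nucleus we define a local momentum, Planck constant and inverse transit time by
\[
k_s=Z^{1/2}\min(s^{-1/2},s^{-3/2}),\qquad\hbar_s=(sk_s)^{-1},\qquad\eps_s=k_s/s .
\]
We also write $k(x)$ for $k_s$ at $s=\min(|x|+1/Z,L)$. The function $1/k(x)$ is Lipschitz, uniformly in $Z$.

\subsection{A Priori Bounds}

\begin{lemma}[A priori bounds]\label{le:apriori}\leavevmode
\begin{itemize}
\item[(i)] If $|y|\le(1-\delta)L$ and $E\gtrsim Z^{1/2}\ev y^{-5/2}$, then $(1+h^2/E^2)^{-1}(y,y)\le C_\delta E$.
\item[(ii)] If $Z^{1/2}\lesssim E\le Z^2$, then $|\nabla|+(Z/|x|)^{1/2}\lesssim(Z^{1/2}/E)^{2/3}(E+|h|)$.
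\item[(iii)] $\rho\lesssim k^2$ and $\int_{|x|\ge L}\rho\lesssim(Z/L)^{1/2}$. Hence $\int_{|x|\ge s}\rho\lesssim Z/s$ for $1\le s\le L$.
\item[(iv)] If $|z|\le L/2$ and $r\le\max(1,|z|/4)$, then $\|Q\chi_{r,z}P\|_2^2\lesssim rk_{|z|+r}$.
\end{itemize}
For $-\frac12\Delta-Z/|x|$, bound (i) holds for all $y$ and $E>0$. Bounds (iii) and (iv) on $\rho$ and $\|Q\chi P\|_2$ then hold with $k_s^2=Z/s$ and $L=\infty$.
\end{lemma}

By (i) and the Schwarz inequality, $g(h/E)$ has kernel $O(E)$ whenever $|g(\lambda)|\lesssim\ev\lambda^{-2}$. We call this the \emph{density of states bound}.

\begin{proof}
1. For (i) we must show that $|u(y)|^2\lesssim E\|u\|^2+E^{-1}\|hu\|^2$. If $E\ge k(y)^2$, this is the local elliptic estimate on $B(y,cE^{-1/2})$, where the rescaled potential is bounded in $L^{3/2}$. If $\eps_{|y|}\le E\le k(y)^2$, it is Lemma~\ref{le:helm} with $\kappa=k(y)$ and $\varrho=c\kappa/E$.

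There remains the case $|y|\le1$ and $Z^{1/2}\le E\le\min(\eps_{|y|},Z^2)$. We use the Levi-Civita substitution $x=w^2$, $w\in\mathbb C$. The function $v(w)=u(w^2)$ satisfies
\[
-(\Delta+n)v=8|w|^2(hu)(w^2),\qquad n=8|w|^2U(w^2).
\]
For $|w|\le2$ we have $n\asymp Z$ and $|\nabla n|\lesssim Z$. Put $\varrho=(Z^{1/2}/E)^{1/3}$, so that $\max(|y|,Z^{-1})\le\varrho^2\le1$. Apply Lemma~\ref{le:helm} on $B(0,2\varrho)$ with $r=c\varrho$. For small $c$, the integral over $B(0,c\varrho)$ on the right can be absorbed on the left. Since $\|u\|^2=2\int|w|^2|v|^2$, we get
\begin{equation}\label{eq:LC}
\int_{|x|\le4\varrho^2}\frac{|u|^2}{|x|}=2\int_{B(0,2\varrho)}|v|^2\lesssim\varrho^{-2}\|u\|^2+\varrho^4Z^{-1}\|hu\|^2 .
\end{equation}
Now Lemma~\ref{le:helm} on $B(\sqrt y,\varrho)$ gives (i).

2. Bound \eqref{eq:LC} and $-\Delta\le2h+CZ/|x|$ give $-\Delta+Z/|x|\lesssim\varrho^4(E^2+h^2)$. The square root is operator monotone, so (ii) follows.

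3. For a spectral projection $\Pi\le P$ and a real Lipschitz function $g$,
\begin{equation}\label{eq:IMS}
\tfrac12\|\nabla g\Pi\|_2^2+\int g^2\rho_{|h|\Pi}=\int\big(Ug^2+\tfrac12|\nabla g|^2\big)\rho_\Pi ,
\end{equation}
where $\nabla g\Pi$ is a product of operators. Let $m=\sup\rho/k^2<\infty$, and let $g$ be a cutoff to $B(y,c/k(y))$. The Lieb-Thirring inequality and \eqref{eq:IMS} give $\int g^4\rho^2\lesssim mk(y)^2$. Since $-\frac12\Delta\sqrt\rho\le U\sqrt\rho$, the local bound for subsolutions yields $\rho(y)^2\lesssim mk(y)^4$. Hence $m\lesssim1$. For hydrogen we apply this to the projections onto finitely many shells. The second bound in (iii) follows from \eqref{eq:IMS} when $g$ rises from $0$ to $1$ in the layer $L-1/k_L\le|x|\le L$.

4. If $rk_{|z|+r}\le1$, then (iv) follows from $\|Q\chi P\|_2^2\le\int\chi\rho\lesssim r^2k_{|z|+r}^2$. Otherwise suppose first that $r\le|z|/4$, and put $E=k_{|z|}/r$. By (i), the part $1(-E\le h<0)$ of $P$ contributes $O(r^2E)$. For $\Pi=1(-2E'\le h<-E')$ with $E'\ge E$, the spectral theorem, \eqref{eq:IMS} and (i) give
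\begin{equation}\label{eq:comm}
\|Q\chi\Pi\|_2^2\le E'^{-2}\|[h,\chi]\Pi\|_2^2\lesssim r^2E^2/E' .
\end{equation}
We sum this over $E'=2^jE$. The argument applies to every bump function on the scale $r$. If $r>|z|/4$, split $\chi$ into such bumps on the dyadic annuli $1/Z\le s\lesssim r$, plus one piece in $|x|\lesssim1/Z$. The bounds $(sk_s)^{1/2}$ for the norms form a geometric series.
\end{proof}

Since $\|Q\chi P\|_2^2=\frac12\iint P(x,y)^2(\chi(x)-\chi(y))^2$, integrating (iv) over $z$ gives
\begin{equation}\label{eq:tail}
\iint_{s/2\le|x|\le2s,\ |x-y|\ge r}P(x,y)^2\lesssim s^2k_s/r\qquad(r\le s/8,\ s\le L/8).
\end{equation}
Also $r^{-2}\int\|Q\chi_{r,z}P\|_2^2\,dz\asymp\iint P(x,y)^2\min(1,|x-y|^2/r^2)$, which decreases in $r$. Fix
\[
R=Z^{-1/20}.
\]
Using (iv) for $|z|\le Z^{1/3}$ and (iii) for larger $|z|$, we obtain
\begin{equation}\label{eq:large}
\int_{r\ge R}\|Q\chi P\|_2^2\,d\nu\lesssim R^{-3}\int\|Q\chi_{R,z}P\|_2^2\,dz\lesssim R^{-2}Z^{2/3}\le Z^{4/5}.
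\end{equation}

\section{Semiclassics for the Mean-field Operator}\label{sec:semi}

Let $\mathcal E^\HF(P)$ be the energy of the Slater determinant with density matrix $P$. This section is devoted to the following result.

\begin{theorem}[Energy of the reference state]\label{thm:semi}
We have $Z-\Tr P\asymp Z^{3/5}$. With a constant $c_2$,
\[
\mathcal E^\HF(P)=-\tfrac12Z^2\ln Z+c_2Z^2-c^{\rm D}Z^{3/2}+\tfrac1{24}Z\ln Z+(c^{\rm core}-c^{\rm resp})Z+o(Z).
\]
Moreover $\|\rho-\rho_*\|_{L^1}\lesssim Z^{3/5}$, and
\begin{equation}\label{eq:Dlarge}
\int_{r\ge R}\Big(\int\chi(\rho-\rho_*)\Big)^2d\nu=o(Z).
\end{equation}
\end{theorem}

\subsection{Remainder Estimates}

Let $1/Z\le s\le L/8$. In the variable $x/s$, the operator $H_s=k_s^{-2}h$ has the form of Section~\ref{sec:tools} with $\hbar=\hbar_s$, on an annulus around the unit circle. By the density of states bound, $\hbar g_j(H_s/\hbar)$ has a bounded kernel there. Fix a large integer $n_0$ and put
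\[
\eta_s=\hbar_s^{100}+\sup\big|\hbar\Tr\Op(b)g_j(H_s/\hbar)\big| .
\]
The supremum is over $j=0,1$ and over symbols supported in $\frac12\le|x|\le2$ with $\|b\|_{C^{n_0}}\le1$.

\begin{lemma}[Remainders]\label{le:eta}
We have $\eta_s\lesssim\min(1,\hbar_s^{100}+s^{3/2})$. For fixed $s$, $\eta_s\to0$ as $Z\to\infty$. For $-\frac12\Delta-Z/|x|$ we have $\eta_s\lesssim\hbar_s^{100}$ for all $s\ge1/Z$, where $\hbar_s=(Zs)^{-1/2}$.
\end{lemma}

\begin{proof}
1. The density of states bound gives $\eta_s\lesssim1$. By (S1), the part of $b$ away from the zero energy surface is negligible. We may therefore take $b$ real and supported near that surface.

2. Let $s$ be fixed. By compactness it suffices to consider a fixed smooth $b$. The potential of $H_s$ converges in $C^\infty_{\rm loc}(\R^2\setminus0)$ to the rescaled $V$. Note that every bounded, rapidly decreasing function has a Schwartz majorant $g_+$ with $\supp\hat g_+\subset(-t_0,t_0)$. One may take a weighted sum of translates of one nonnegative function of this kind.

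Let $\hat g\in C_c^\infty([-T,T]\setminus\{0\})$. Consider the zero energy points of $\supp b$ which have zero angular momentum or a period at most $T$. They form a compact set, of measure zero by Lemma~\ref{le:TF}(iii). By (S3) for $g_+$, the part of $b$ in a small neighbourhood of this set contributes arbitrarily little to $\limsup|\hbar\Tr\Op(b)g(H_s/\hbar)|$. We cut the rest of $b$ into pieces whose supports do not return to themselves at times in $\supp\hat g$. They are negligible by (S2). So (S3) extends to all $\hat g\in C_c^\infty(\R)$.

The function $g_j-\delta^jg_j(\cdot/\delta)$ has Fourier transform in $C_c^\infty(\R\setminus\{0\})$, so it contributes $o(1)$. The function $\delta^jg_j(\cdot/\delta)$ is dominated by $g_+(\cdot/\delta)$, so it contributes $O(\delta)+o(1)$. Hence $\eta_s\to0$.

3. Let $s$ be small. Consider the Kepler orbits starting in
\[
\Sigma_+=\{\tfrac12\le|x|\le2,\ x\cdot p\ge0,\ \tfrac12p^2=|x|^{-1}\}.
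\]
Along them $x\cdot p$ increases strictly, and $|x(t)|\sim(9t^2/2)^{1/3}$ uniformly. Choose $t_*$ and $\lambda\ge16$ such that $\frac34\lambda<|x(t_*)|<\frac32\lambda$ on all of them. Choose $b_0=1$ near $\Sigma_+$, with support so close to $\Sigma_+$ that these properties persist up to time $t_*$ and $|x(t)|>\frac13$. They also persist for the potential of $H_s$, if $s$ is below a small constant $s_*$.

Let $B_s$ be $\Op(b_0)$ on the scale $s$. Let $0\le\varphi\le1$ be equal to $1$ near $0$, with sufficiently small support. After time $t_*$, rescaling by $\lambda$ and the energy cutoff $\varphi$, the orbits lie where $b_0=1$. Hence (S1) and (S2) give
\begin{equation}\label{eq:step}
\big\|(1-B_{\lambda s})\varphi(h/k_{\lambda s}^2)e^{-it_*h/\eps_s}B_s\big\|+\sup_{0\le t\le t_*}\big\|1_{|x|\le s/4}\,e^{-ith/\eps_s}B_s\big\|=O(\hbar_s^\infty).
\end{equation}

4. Choose $E\asymp\max(\hbar_s^{100}\eps_s,C_1Z^{1/2})$ with $C_1$ large and $\eps_s/E$ dyadic. We may assume $E<\eps_s$. Then
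\[
f_j-f_j^{\eps_s}=(f_j-f_j^E)+\sum_{E'=2^iE<\eps_s}(f_j^{E'}-f_j^{2E'}).
\]
By the density of states bound, the first term contributes $O(E/\eps_s)$ to $\eta_s$. This is the claimed size. We show that each term of the sum is negligible.

Such a term is a superposition of operators $e^{-ith}$ with $|t|\asymp1/E'$. Let $J$ be the number of steps \eqref{eq:step}, on the scales $s,\lambda s,\lambda^2s,\dots$, needed to cover these times. Then $\eps_{\lambda^Js}\asymp E'$, so $\lambda^Js\le s_*$ and $J\lesssim1+|\ln\hbar_s|$. The product $\varphi_*=\prod_{i\le J}\varphi(h/k_{\lambda^is}^2)$ equals $1$ on $|h|\le cE'/\hbar_s$. By rapid decay and the density of states bound, it can be inserted at a cost $O(\hbar_s^\infty)$. It remains to show that
\[
\Tr e^{-ith}\varphi_*\Op(b)=O(\hbar_s^\infty).
\]

Replacing $t$ by $-t$ conjugates this trace. Replacing $b(x,p)$ by $b(x,-p)$ does not change it, because $h$ is real. So we may assume that $t>0$ and that $b_0=1$ near $\supp b$. If $t\le t_*/\eps_s$, the trace is negligible because no orbit returns to its starting point.

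Otherwise we iterate \eqref{eq:step}, using one factor of $\varphi_*$ in each step. Earlier errors grow by at most $C^J$, which is a fixed power of $1/\hbar_s$. The boundedly many unused factors of $\varphi_*$ are pseudodifferential on the last scale. We conclude that $1_{|x|\le4s}\,e^{-ith}\varphi_*\Op(b)$ is negligible, and hence so is the trace.

For hydrogen there is no restriction $\lambda^Js\le s_*$, and we take $E\asymp\hbar_s^{100}\eps_s$.
\end{proof}

\subsection{Asymptotics on Annuli}

Put $\sigma=\rho-U/2\pi$, $e=\rho_{hP}$ and $\xi(x)=\frac12\int P(x,y)^2|x-y|^{-1}dy$. Lemma~\ref{le:smooth} and the density of states bound give, for $|x|\asymp s$ and $|x-y|\le cs$,
\begin{equation}\label{eq:pointwise}
\big|P(x,y)-P^0_{\sqrt{2U((x+y)/2)}}(x-y)\big|\lesssim k_s^2\big(\hbar_s+|x-y|^2/s^2\big).
\end{equation}
In the same way $|\sigma(x)|\le C_\delta\,\eps_{|x|}$ for $|x|\le(1-\delta)L$. For $|x|\le1/Z$ this follows from Lemma~\ref{le:apriori}(iii).

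\begin{lemma}[Local asymptotics]\label{le:local}
Let $1/Z\le s\le L/8$. Let $F(s\,\cdot)$ be supported in $\frac12\le|x|\le2$ and bounded in $C^{n_0}$. Then, for some $c>0$,
\begin{gather*}
\Big|\int F\sigma\Big|\lesssim\eta_sk_ss,\qquad\Big|\int F\Big(e+\frac{U^2}{4\pi}+\frac{\Delta U}{24\pi}\Big)\Big|\lesssim\eta_sk_s^2,\\
D(F\sigma)+\Big|\int F\Big(\xi-\frac{(2U)^{3/2}}{3\pi^2}\Big)\Big|\lesssim(\eta_s+\hbar_s)^ck_s^2s .
\end{gather*}
The same holds for hydrogen, for all $s\ge1/Z$.
\end{lemma}

\begin{proof}
The first line follows from Lemma~\ref{le:smooth} and the definition of $\eta_s$. For the second we use the variable $x/s$, in which $k_s^2s$ becomes $\hbar^{-2}$. We may assume that $\hbar$ is small, since $\xi\lesssim k^3$. Let
\[
\Upsilon(X,u)=\hbar\,g_0(H_s/\hbar)(X+\tfrac\hbar2u,X-\tfrac\hbar2u),
\]
which is bounded. Up to $O(\hbar^\infty)$ we have $F\sigma=\hbar^{-1}F\Upsilon(\cdot,0)$. The Fourier transform of $F\Upsilon(\cdot,0)$ is bounded in $L^2$ and is pointwise $O(\eta_s\ev q^{n_0})$. Hence $\hbar^2D(F\sigma)\lesssim\eta_s^2m^{2n_0+1}+m^{-1}$ for all $m\ge1$.

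For the exchange energy let $r_1=\hbar^{4/9}$. By \eqref{eq:tail}, the region $|x-y|\ge r_1$ contributes $O(\hbar^{-1}r_1^{-2})=O(\hbar^{-17/9})$. The same is true for the free kernel. In the remaining region write $P=P^0+\mathcal R+\hbar^{-1}\Upsilon$, where $P^0$ and $\mathcal R$ are the main term and the error in Lemma~\ref{le:smooth}.

By \eqref{eq:bessel}, the term $(P^0)^2$ gives the asserted expression once $F(x)$ is replaced by $F(\frac{x+y}2)$. By symmetry this replacement costs $O(\hbar^{-1}|\ln\hbar|)$. Taking absolute values, the terms $P^0\mathcal R$, $\mathcal R^2$ and $\hbar^{-2}\Upsilon^2$ are at most of the orders
\[
\hbar^{-5/2}r_1^{3/2},\qquad\hbar^{-4}r_1^5,\qquad\hbar^{-2}r_1 .
\]
All three are $O(\hbar^{-17/9})$. Up to an error of that size, the remaining term is
\[
\hbar^{-2}\iint_{|u|\le r_1/\hbar}F(X)\,\frac{P^0_{\sqrt{2A(X)}}(u)}{|u|}\,\Upsilon(X,u)\,dX\,du .
\]
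A smooth restriction to $1/m\le|u|\le m$ changes the integral by $O(m^{-1/2})$. The restricted integral equals $\hbar\Tr\Op(b)g_0(H_s/\hbar)$ with $\|b\|_{C^{n_0}}\lesssim m^C$. We take for $m$ a small negative power of $\eta_s+\hbar$.
\end{proof}

For hydrogen with $Z=1$ these bounds are summable over dyadic $s\ge1$. So the limit defining $c^{\rm core}$ exists and is independent of $\theta$. Likewise $\int\theta_\Lambda\sigma^\Hy$ converges, and $\theta$ may be replaced by $e^{-|x|}$ without changing the limit. With Lemma~\ref{le:24} and some constant $c_S$ we get
\begin{equation}\label{eq:hyd}
\begin{gathered}
\int\theta_\Lambda\sigma^\Hy=\frac1{24}+O(\Lambda^{-49}),\\
\int\theta_\Lambda\Big(e^\Hy+\frac{1_{|x|>1}}{4\pi|x|^2}\Big)-\int\frac{1-\theta_\Lambda}{24\pi|x|^3}=c_S+O(\Lambda^{-49}),
\end{gathered}
\end{equation}
where $e^\Hy$ is the energy density of $P^\Hy$.

\subsection{Comparison with Hydrogen}

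\begin{lemma}[Core comparison]\label{le:core}
Let $h_Z=-\frac12\Delta-Z/|x|$ and $E_0=\eps_{s_0}\asymp Z^{7/5}$. For $|x|,|y|\le s_0/4$ and $j=0,1$,
\[
|f_j(h)(x,y)-f_j(h_Z)(x,y)|\lesssim E_0^{j+1}.
\]
\end{lemma}

\begin{proof}
Let $E\ge E_0$ and $u=(h_Z\mp iE)^{-1}\delta_y$. By Lemma~\ref{le:apriori}(i), $\|u\|^2\lesssim1/E$. Let $g$ be a cutoff in the annulus $s_0/3\le|x|\le s_0$. Test the equation for $u$ with $g^2\bar u$. The real part gives $\|g\nabla u\|\lesssim k_{s_0}\|u\|_{L^2(\supp g)}$. The imaginary part then gives $E\|gu\|^2\lesssim E_0\|u\|^2_{L^2(\supp g)}$.

We iterate this with nested cutoffs. Let $\vartheta$ be a cutoff equal to $1$ on $|x|\le s_0/2$ and to $0$ on $|x|\ge2s_0/3$. Then $\|[h,\vartheta]u\|\lesssim E_0(E_0/E)^nE^{-1/2}$ for every $n$. Since
\[
(h\mp iE)^{-1}\delta_y-\vartheta u=-(h\mp iE)^{-1}[h,\vartheta]u,
\]
the two resolvent kernels at $(x,y)$ differ by $O((E_0/E)^n)$.

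Now write
\[
\frac\pi2\operatorname{sgn}\lambda=\Big[\arctan\frac{E_0}\lambda-\frac{E_0\lambda}{\lambda^2+E_0^2}\Big]+\frac{E_0\lambda}{\lambda^2+E_0^2}+\int_{E_0}^\infty\frac{\lambda\,dE}{\lambda^2+E^2}.
\]
The bracket is $O(\ev{\lambda/E_0}^{-3})$, and the density of states bound applies to it. The other terms are resolvents. This proves the case $j=0$. For $j=1$, multiply the identity by $\lambda$ and use $\lambda^2/(\lambda^2+E^2)=1-E\operatorname{Im}(\lambda-iE)^{-1}$. Terms that are constant or linear in $\lambda$ cancel in the difference.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:semi}}

1. By Lemma~\ref{le:TF}, $Z-\int_{|x|\le L}U/2\pi\asymp Z/L$. Also $\int_{|x|\le(1-\delta)L}|\sigma|\le C_\delta Z^{1/2}$. By Lemma~\ref{le:apriori}(iii), $\rho$ has mass at most $C\delta Z/L+C(Z/L)^{1/2}$ outside this disc. A small $\delta$ gives the claims on $\Tr P$ and $\|\rho-\rho_*\|_{L^1}$.

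2. By \eqref{eq:Phi},
\[
\mathcal E^\HF(P)=\int\mathcal F-D(\rho_*)+D(\rho-\rho_*),\qquad\mathcal F=e+\Phi\rho-\xi .
\]
The semiclassical counterpart of $\mathcal F$ is
\[
\mathcal F^{\rm sc}=-\frac{\tilde U^2}{4\pi}+\frac{(\tilde U-U_*+Z^{1/2}\phi)\tilde U}{2\pi}-\frac{(2\tilde U_+)^{3/2}}{3\pi^2}.
\]
We use the partition $1=\theta_{s_1}+\sum_{2s_1\le s\le L/8}\psi_s+(1-\theta_{L/8})$.

For $|x|\ge L/16$, the functions $\rho$ and $\rho_*$ are bounded and have $L^1$-norm $O(Z^{3/5})$. Using \eqref{eq:IMS} for $e$, we see that the last piece of the partition contributes $o(Z)$ to every term, exact or semiclassical.

On the annuli we apply Lemma~\ref{le:local}. Here $\hbar_s\lesssim Z^{-1/40}$ and $k_s^2s=Z\min(1,s^{-2})$. By Lemma~\ref{le:eta} and dominated convergence,
\[
\sum_s\eta_sk_s^2+\Big(\sum_s\big[(\eta_s+\hbar_s)^ck_s^2s\big]^{1/2}\Big)^2+Z\ln Z\sum_{s\le4s_0}\eta_sk_ss=o(Z).
\]
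The function $\Phi$ and its scaled derivatives are $O(k_s+1_{s\le4s_0}Z\ln Z)$. Therefore
\begin{equation}\label{eq:outer}
\int(1-\theta_{s_1})\mathcal F=\int(1-\theta_{s_1})\Big(\mathcal F^{\rm sc}-\frac{\Delta\tilde U}{24\pi}\Big)+o(Z),\qquad D(\rho-\rho_*-\theta_{s_1}\sigma)=o(Z).
\end{equation}
We have used that $\|\tilde U-U_*\|_{L^2}^2\lesssim Z^{4/5}\ln^2Z$, by \eqref{eq:inner}. In \eqref{eq:outer} we may replace $\Delta\tilde U$ by $Z|x|^{-3}$. Indeed, $\tilde U-Z/|x|$ vanishes on $\supp\theta_{s_1}$ and has no flux at infinity. Since $\|\theta_{s_1}\sigma\|_{L^1}\lesssim Z^{1/20}$, the second bound in \eqref{eq:outer} implies \eqref{eq:Dlarge}.

3. On $\supp\theta_{s_1}$ we replace $h$ by $h_Z$, using Lemma~\ref{le:core}. The errors in $\int\theta_{s_1}e$, in $\int\theta_{s_1}\Phi\rho$ and in the squared Coulomb norm are at most of the orders $E_0^2s_1^2$, $E_0s_1^2Z\ln Z$ and $E_0^2s_1^3$. In $\int\theta_{s_1}\xi$, the region $|y|\le s_0/4$ gives an error $O(E_0Z^2s_1^2s_0)$, and its complement gives $O(Zs_1/s_0)$. All these errors are $O(Z^{9/10})$.

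On the same set, $\Phi=-Z(\ln(|x|/2)+\gamma_E)+O(Z^{1/2})$ by Lemma~\ref{le:TF}. Rescale by $Z$, put $\Lambda=Zs_1$, and use \eqref{eq:hyd}. This gives
\begin{align*}
\int\theta_{s_1}\mathcal F+D(\theta_{s_1}\sigma)={}&Z^2\int\theta_\Lambda e^\Hy+\int\theta_{s_1}\Big(\mathcal F^{\rm sc}+\frac{Z^2}{4\pi|x|^2}\Big)\\
&+\tfrac1{24}Z\ln Z+c^{\rm core}Z+o(Z).
\end{align*}
We add \eqref{eq:outer} and use the second formula in \eqref{eq:hyd}:
\[
\mathcal E^\HF(P)=c_SZ^2+\int\Big(\mathcal F^{\rm sc}+\frac{Z^21_{|x|\le1/Z}}{4\pi|x|^2}\Big)-D(\rho_*)+\tfrac1{24}Z\ln Z+c^{\rm core}Z+o(Z).
\]

4. The function $u\mapsto Z^{1/2}\phi u/2\pi-(2u_+)^{3/2}/3\pi^2$ is stationary at $u=ZV$. Hence
\[
\mathcal F^{\rm sc}=-\frac{U_*^2}{4\pi}+Z^{3/2}\Big(\frac{\phi V}{2\pi}-\frac{(2V)^{3/2}}{3\pi^2}\Big)+O\Big((\tilde U-U_*)^2+\frac{(\tilde U-ZV)^2}{\sqrt{ZV}}\Big),
\]
and the error has integral $o(Z)$. By Lemma~\ref{le:TF}(i),
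\[
\frac{U_*^2}{4\pi}+\frac12\rho_*(\rho_**|x|^{-1})=\frac{U_*}{4\pi}\Big(\frac Z{|x|}+Z^{1/2}\phi\Big),\qquad\int\frac{V_1}{|x|}=\int\phi V .
\]
So the terms $Z^{3/2}\int\phi V$ cancel. We obtain the theorem with
$c_2=c_S-\frac1{4\pi}\int(V/|x|-1_{|x|\le1}|x|^{-2})$. \qed

\section{Correlations}\label{sec:many}

\subsection{Expansion around the Reference State}

Let $\Psi$ be a normalized state of finite kinetic energy with $N'=Z+O(Z^{3/5})$ electrons. Let $\gamma$ be its density matrix, and let $\ev\cdot$ denote expectation in $\Psi$. Put
\[
\Gamma=\gamma-P,\qquad\gamma'=Q\gamma Q+P(1-\gamma)P\ge\Gamma^2,\qquad T=\Tr h\Gamma=\Tr|h|\gamma' .
\]
We call a quantity \emph{small} if it is $o(1)(Z+T)$, uniformly in $\Psi$.

We work in Fock space. Let $\Omega$ be the Slater determinant of $P$. The operators $c_x=a(Q\delta_x)$ and $d_x=a^*(P\delta_x)$ annihilate particles and holes, and $\|d_x\|^2=\rho(x)$. Colons denote normal ordering with respect to them. Let $\cN$ count particles and holes, and let $\bT$ be their total energy, each having the one-body energy $|h|$. Thus $\ev\cN=\Tr\gamma'$ and $\ev\bT=T$.

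With $X(M)=d\Gamma(M)-\Tr MP$, Wick's theorem gives
\begin{equation}\label{eq:wick}
\begin{aligned}
\ev{\wick{X(M)X(M')}}&=\ev{X(M)X(M')}-\mathcal C(M,M'),\\
\mathcal C(M,M')&=\Tr PMQM'+\Tr\Gamma(MQM'-M'PM),\\
\mathcal C(M^*,M)&=\|QM\gamma^{1/2}\|_2^2+\|(1-\gamma)^{1/2}MP\|_2^2-\|QMP\|_2^2 .
\end{aligned}
\end{equation}
Let $K=\int\chi P\chi\,d\nu$ be the exchange operator. Let $v_<$ and $v_>$ be the parts $r<R$ and $r\ge R$ of \eqref{eq:FL}. Normal ordering the Hamiltonian gives
\begin{equation}\label{eq:H}
\ev{H_{N',Z}}=\mathcal E^\HF(P)+T+\Tr Y\Gamma+\int\big(v_>*(\rho-\rho_*)\big)\rho_\Gamma+\frac12\int\ev{\wick{X(\chi)^2}}\,d\nu ,
\end{equation}
where $Y=\Phi-K+v_<*(\rho-\rho_*)$.

We fix the following parameters:
\[
\alpha=\tfrac1{100},\qquad\ell=Z^{3/10},\qquad\mu(x)=Z^{1/2}\max(1,|x|)^{-3/2}.
\]
Note that $k_\ell=Z^{1/20}$. Let $1_s$ be the characteristic function of $\{|x|\le4s\}$ if $s\le1$, and of $\{s/4\le|x|\le4s\}$ if $s>1$.

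\begin{lemma}[Excitations]\label{le:exc}\leavevmode
\begin{itemize}
\item[(i)] $\|\Gamma\|_1\lesssim Z^{-1/8}(Z+T)$ and $\|\Gamma\|_2\lesssim Z^{-5/8}(Z+T)$.
\item[(ii)] For $s\le4\ell$, \ $k_s\|1_s\Gamma1_s\|_1\lesssim(\ln Z+|\ln s|)\min(s,1/s)^{1/2}(Z+T)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Use Lemma~\ref{le:apriori}(i) for $|x|\le Z^{1/4}$ and Lemma~\ref{le:apriori}(iii) elsewhere. This gives $\Tr1(-Z^{1/4}\le h<0)\lesssim Z^{3/4}$. Hence
\[
\|\Gamma\|_2^2\le\Tr\gamma'=2\Tr P(1-\gamma)+N'-\Tr P\lesssim Z^{-1/4}(Z+T).
\]
Also $\|\Gamma\|_1\le\Tr\gamma'+2\|P\|_2\|\Gamma\|_2$.

(ii) Cut the spectrum of $|h|$ into the window $|h|\le\min(k_s,Z^{1/2})$, dyadic shells up to $E_{\max}=Z^3(1+1/s)$, and the rest. The window block of $\Gamma$ contributes $O(k_ss^2)$ to the trace norm. Let $\Pi$ be the shell at energy $E$, and let $\Pi'\le1(|h|\le2E)$. Then
\[
\|1_s\Pi'\Gamma\Pi\|_1\le\|1_s\Pi'\|_2\|\Gamma\Pi\|_2\lesssim(Es^2)^{1/2}(T/E)^{1/2}.
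\]
This also covers the blocks that connect $|h|>E_{\max}$ with lower energies. The last diagonal block is positive and has trace at most $T/E_{\max}$. Now use $k_s^2s^2=Z\min(s,1/s)$.
\end{proof}

\subsection{One-body Terms}

\begin{lemma}[Self-consistency]\label{le:Y}
$\Tr Y\Gamma$ is small.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:exc}(i) we may discard operators of norm $O(Z^{1/10})$. This removes the multiplication operators on $|x|\ge\ell$, and the part $r\ge R$ of $K$.

1. For $|x|\le\ell$, the bound $|\rho-\rho_*|\lesssim\eps_{|x|}$ gives $|v_<*(\rho-\rho_*)|\lesssim k_{|x|}\min(1,R/|x|)$. Apply Lemma~\ref{le:exc}(ii) on dyadic annuli. The contribution is $O(R^{1/2}\ln Z)(Z+T)$. In the same way, \eqref{eq:inner} shows that $U-U_*$ contributes $O(Z^{1/2}s_0\ln^2Z)(Z+T)$. It remains to consider $K-Z^{1/2}\phi$.

2. Let $K_s$ be the part of $K$ with $r<R$ and $s/2<|z|+r\le s$. Then $K_s=1_sK_s1_s$. Since $0\le\chi P\chi\le\min(1,\int\chi\rho)\chi$, we have $\|K_s\|\lesssim k_s$. The same bound removes the part $|z|\ge\ell$. Also $Z^{1/2}\phi\lesssim k_{|x|}$.

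Let $\beta>0$ be a small constant. By Lemma~\ref{le:exc}(ii), the operator $(1-\sum_{Z^{-\beta}\le s\le Z^\beta}\psi_s)(K-Z^{1/2}\phi)$ gives a small contribution. So we fix $s\in[Z^{-\beta},Z^\beta]$ and write $\lessapprox$ for bounds up to a factor $CZ^{C\beta}$. It suffices to show that
\[
|\Tr\psi_s(K-Z^{1/2}\phi)\Gamma|\lessapprox Z^{-\alpha/2}(Z+T).
\]

3. Put $\kappa(x)=\sqrt{2ZV(x)}$ and $\varrho=Z^{-1/2+\alpha}$, and define
\[
(Y_0u)(x)=\psi_s(x)\int_{|y|\le\varrho}\frac{P^0_{\kappa(x)}(y)}{|y|}\big[u(x-y)-J_0(\kappa(x)|y|)u(x)\big]dy .
\]
By \eqref{eq:tail}, the part of $\psi_sK$ with $|x-y|\ge Z^{-2/9}$ has Hilbert-Schmidt norm $\lessapprox Z^{7/12}$. The rest of $\psi_s(K-Z^{1/2}\phi)-Y_0$ is localized by $1_s$ on both sides. By \eqref{eq:pointwise}, \eqref{eq:bessel} and Schur's test, its norm is $\lessapprox Z^{1/3}+Z^{1/2-\alpha/2}$. Lemma~\ref{le:exc} handles both parts, so only $\Tr Y_0\Gamma$ is left.

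Schur's test also gives
\begin{equation}\label{eq:Y0}
\begin{gathered}
\|Y_0\|\lessapprox Z^{1/2},\qquad\|Y_0-Y_0^*\|\lessapprox Z^{2\alpha},\\
\|[h,Y_0]u\|\lessapprox Z^{1/2+\alpha}\big\||\nabla u|+Z^{1/2}|u|\big\|_{L^2(s/3\le|x|\le3s)} .
\end{gathered}
\end{equation}
In the last bound, the derivatives in $[\Delta,Y_0]$ fall only on $u$, $\psi_s$ and $\kappa$.

4. The operator $Y_0$ almost vanishes at the Fermi level. To see this, let $G_r$ be the radial solution of $(\Delta+\kappa^2)G_r=0$ on $0<t\le r$ with $G_r(r)=0$ and $2\pi rG_r'(r)=-1$. The quantity $(tG_r')^2+\kappa^2t^2G_r^2$ increases in $t$, so $|G_r(t)|\le\frac1{2\pi}\ln(r/t)$. By Green's formula, the mean of $u$ over $\partial B(x,r)$ equals
\[
J_0(\kappa r)u(x)+\int_{B(x,r)}G_r(|x-y|)(\Delta+\kappa^2)u(y)\,dy .
\]
On $B(x,\varrho)$ we have $|(\Delta+\kappa(x)^2)u|\lessapprox|hu|+Z\varrho|u|$. Therefore
\[
\|Y_0u\|\lessapprox Z^{1/2}\varrho^2\big(\|hu\|+Z\varrho\|u\|\big).
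\]

Let $E=Z^{1/2+2\alpha}$ and $O=1(|h|>E)$. We have shown that $\|Y_0(1-O)\|\lessapprox Z^{4\alpha}$. By \eqref{eq:Y0} we may freely exchange $Y_0$ and $Y_0^*$. So only $\Tr OY_0O\Gamma$ remains. Its particle-particle and hole-hole blocks are bounded by $\|Y_0\|T/E\lessapprox Z^{-2\alpha}T$. For the other two blocks, the argument of \eqref{eq:comm} and \eqref{eq:Y0} give
\[
\|QY_0PO\|_2\|O\Gamma\|_2\lessapprox Z^{1+\alpha}E^{-1/2}(T/E)^{1/2}=Z^{1/2-\alpha}T^{1/2}.\qedhere
\]
\end{proof}

\subsection{Two-body Terms}

Choose dyadic energies $E_*\asymp Z^{1-\alpha}$ and $E^*\asymp Z^{12}$. Put $P_*=1(h<-E_*)$ and $Q_*=1(E_*<h\le E^*)$. Define
\[
\cA=\{(r,z):Z^{-4}\le r<R,\ |z|\le\ell\},\qquad B_\chi=X(P_*\chi Q_*),\qquad\cW=\frac12\int_\cA B_\chi^2\,d\nu .
\]
The operator $\cW$ annihilates two particles and two holes. It is the only part of the interaction that matters to our accuracy.

\begin{lemma}[Reduction to pair excitations]\label{le:two}
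The integral $\int_\cA\|B_\chi\Psi\|^2d\nu$ is small. Up to a small error,
\[
\frac12\int_\cA\ev{\wick{X(\chi)^2}}\,d\nu\ge2\re\ev\cW .
\]
\end{lemma}

\begin{proof}
1. For dyadic $E$ let $\Pi_E=1(E<|h|\le2E)$ and $O_E=1(|h|>E)$. Let $n_E$ be the density of $O_E\gamma'O_E$. Define an energy density by
\[
\ft=\mu^2+\sum_EE\,\rho_{\Pi_E\gamma'\Pi_E},\qquad\text{so that}\quad\int\ft\lesssim Z+T,\quad n_E\lesssim\ft/E .
\]
Put $b_\chi^2=r^2\ln Z\int\chi\ft$. Then $\int_\cA b_\chi^2\,d\nu\lesssim R\ln Z\,(Z+T)$ is small.

If $\Tr M_1^*M_2=0$, the bound $\|a(f)\|=\|f\|$ implies
\begin{equation}\label{eq:dG}
\|d\Gamma(M_1^*M_2)\Psi\|\le\min\big(\|M_1\|_2\|M_2\gamma^{1/2}\|_2,\ \|M_2\|_2\|M_1(1-\gamma)^{1/2}\|_2\big).
\end{equation}
Split $P\chi Q$ according to the larger of its two energies, and put a factor $\chi^{1/2}$ on each side. Apply \eqref{eq:dG}, with the density of states bound on the side of lower energy. The energies below $\mu(z)$ contribute $O(r^2\mu(z))$. The shell at $E$ contributes $O(r(E\int\chi\rho_{\Pi_E\gamma'\Pi_E})^{1/2})$. All particle energies above $Z^3$ are treated together, using $\int\chi\rho\lesssim r^2Z^2$. The same applies to $P_*\chi Q_*$, and we obtain
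\begin{equation}\label{eq:B}
\|X(P\chi Q)\Psi\|+\|B_\chi\Psi\|\lesssim b_\chi .
\end{equation}
This proves the first claim.

2. \emph{Short distances: $r<Z^{-\alpha}/k(z)$.} Put $M=P\chi Q$. In
\[
\wick{X(\chi)^2}=\iint\chi(x)\chi(y)\,\wick{a_x^*a_y^*a_ya_x}
\]
insert $a_x=c_x+d_x^*$. The terms with only annihilators or only creators give $X(M)^2+X(M)^{*2}$. The other terms that contain $c_yc_x$ or $c_x^*c_y^*$ add up to
\[
(c_yc_x+I)^*(c_yc_x+I)-I^*I,\qquad I=d_y^*c_x-d_x^*c_y .
\]
Every term of $I^*I$, and every remaining term, can be written with a creator on the left, an annihilator on the right, and two bounded hole operators in between. Hence
\[
\ev{\wick{X(\chi)^2}}\ge2\re\ev{X(M)^2}-Ck(z)^2r^2\int\chi\rho_{\gamma'} .
\]
The $\nu$-integral of the error is at most $CZ^{-\alpha}\int_{|x|\le2\ell}k\rho_{\gamma'}$. For dyadic $E\asymp\mu(x)$ we have $\rho_{\gamma'}\lesssim\mu+n_E$. We use $kn_E\lesssim\ft$ for $|x|\ge1$, and Lemma~\ref{le:apriori}(ii) for $|x|\le1$. The error is then $O(Z^{-\alpha})(Z+T)$.

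3. \emph{Longer distances: $r\ge Z^{-\alpha}/k(z)$.} Let $E=E(z)$ be the dyadic number in $[Z^{3\alpha}\mu(z),2Z^{3\alpha}\mu(z))$. Let $P'$, $W$, $Q'$ be the spectral projections of $h$ for $(-\infty,-E)$, $[-E,E]$, $(E,\infty)$. Write $\chi=M+M^*+M_0$, where
\[
M=P'\chi Q'+P'\chi W+W\chi Q',\qquad M_0=P'\chi P'+W\chi W+Q'\chi Q' .
\]
Since $\Tr\chi W\lesssim r^2E$, Step 1 and \eqref{eq:dG} give $\|X(M)\Psi\|\lesssim b_\chi$. Put $M_1=2M+M_0$. The normal ordered product is symmetric, so
\[
\wick{X(\chi)^2}=\wick{X(M_1)^*X(M_1)}+\wick{X(M)^2}+\wick{X(M)^{*2}}-2\,\wick{X(M)^*X(M)} .
\]
We apply \eqref{eq:wick} and drop $\|X(M_1)\Psi\|^2\ge0$. The contractions satisfy
\begin{gather*}
\mathcal C(M_1^*,M_1)\lesssim\|W\chi W\|_2^2+\int\chi n_E,\qquad\mathcal C(M^*,M)\ge0,\\
|\mathcal C(M,M)|=|\Tr\gamma P'\chi W(Q-P)\chi Q'|\le\|\chi W\|_2\|W\chi Q'\gamma^{1/2}\|_2\lesssim rE^{1/2}b_\chi .
\end{gather*}
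For the second we used $QMP=0$. Therefore
\[
\ev{\wick{X(\chi)^2}}\ge2\re\ev{X(M)^2}-C\Big(\|W\chi W\|_2^2+\int\chi n_E+b_\chi^2+rE^{1/2}b_\chi\Big).
\]

We have $\|W\chi W\|_2^2\lesssim\min(r^2E,r^4E^2)$. Its $\nu$-integral is at most $C\int E(z)^{3/2}dz\lesssim Z^{4/5}$.

Since $1/k$ is Lipschitz, $r\gtrsim Z^{-\alpha}/k(x)$ on $\supp\chi$. So the integral of $\chi(x)$ over the present range is $O(Z^\alpha k(x))$. For $|z|\ge1$, the term $\int\chi n_E$ therefore contributes $O(Z^{-2\alpha})\int\ft$. For $|z|\le1$ the number $E$ is constant, and Lemma~\ref{le:apriori}(ii) gives $Z^\alpha\int_{|x|\le2}kn_E\lesssim Z^{-\alpha}T$. The term $rE^{1/2}b_\chi$ is treated in the next step.

4. In both cases let $M'=M-P_*\chi Q_*$. The products of $M'$ and $P_*\chi Q_*$ vanish in either order, so $X(M')$ commutes with $B_\chi$. Also
\[
\|X(M')^*\Psi\|^2=\|X(M')\Psi\|^2+\Tr\gamma[M',M'^*]\lesssim b_\chi^2+\|M'\|_2^2 .
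\]
It follows that
\[
|\ev{X(M)^2-B_\chi^2}|=|\ev{X(M')(X(M)+B_\chi)}|\lesssim b_\chi^2+b_\chi\|M'\|_2 .
\]
Put $m(z)=\min(E_*,k(z)^2)$, and note that $E(z)\lesssim m(z)$. By Lemma~\ref{le:apriori}(i) and (iii), $\|M'\|_2^2\lesssim r^2m(z)$. Here the energies above $E^*$ contribute at most $\||h|^{1/2}\chi P\|_2^2/E^*\lesssim Z^{-9}\le r^2$. Finally $\int_{|z|\le\ell}m\lesssim Z^{1-\alpha/3}$. By the Schwarz inequality in $z$,
\[
\int_\cA r\,m^{1/2}b_\chi\,d\nu\lesssim\int_{Z^{-4}}^R\frac{dr}r\Big(Z^{1-\alpha/3}\ln Z\int\ft\Big)^{1/2},
\]
which is small.
\end{proof}

\subsection{Completing the Square}

Define $E_2=\ev{\cW^*\Omega,\bT^{-1}\cW^*\Omega}$. Let $S^*$ be the operator, quartic in the creators, for which $[\bT,S^*]=\cW^*$. Thus $S=\int_0^\infty\cW_t\,dt$, where $\cW_t$ arises from $\cW$ by inserting $e^{-t|h|}$ in each annihilator.

Let $(u_j)$ be a real orthonormal basis of the range of $P_*+Q_*$, made of bases for the two ranges. Let $c_j$ annihilate the particle or hole $|h|^{1/2}u_j$, and put $S_j^*=[c_j,S^*]$. Then
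\begin{equation}\label{eq:Sj}
\sum_jc_j^*c_j\le\bT,\qquad\cW=\sum_jS_jc_j,\qquad\sum_j\|S_j^*\Omega\|^2=E_2 .
\end{equation}

\begin{lemma}[Cubic operators]\label{le:cubic}
We have $\big|\sum_j\|S_j^*\Psi\|^2-E_2\big|\lesssim R^2\ln^2Z\;T$. Consequently
\[
|\ev\cW|^2\le T\big(E_2+o(1)T\big).
\]
\end{lemma}

\begin{proof}
Let $\partial_i$ be the graded commutator with the creator of $u_i$. Wick's theorem gives
\[
S_jS_j^*=\sum_{m=0}^3\frac{(-1)^{3-m}}{m!}\sum_{i_1,\dots,i_m}(\partial_{i_1}\cdots\partial_{i_m}S_j)^*(\partial_{i_1}\cdots\partial_{i_m}S_j).
\]
The terms with $m=3$ add up to $E_2$. To bound the others, write
\[
\cW_t=\frac12\iint v(x,y)F_1(x)F_2(x)F_3(y)F_4(y)\,dx\,dy,\qquad v(x,y)=\int_\cA\chi(x)\chi(y)\,d\nu .
\]
Each $F_i(x)$ annihilates the vector $e^{-t|h|}P_*\delta_x$ or $e^{-t|h|}Q_*\delta_x$. We have $\int v(x,y)\,dy\lesssim R$ and $\int v(x,y)^2dy\lesssim\ln Z$. By the density of states bound,
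\[
\|F_i(x)\|^2\lesssim n(t):=\min(E^*,1/t)\,e^{-tE_*},\qquad\int_0^\infty n(t)\,dt\lesssim\ln Z .
\]

Each summation index replaces one annihilator by its vector, in a separate tensor factor. For the index $j$ the vector carries an extra $|h|^{1/2}$, and by symmetry we take this factor to be $F_1$. For any function $G$ with values in a Hilbert space, the spectral theorem gives
\[
\Big\|\int_0^\infty|h|^{1/2}e^{-t|h|}G(t)\,dt\Big\|^2\le\frac12\int_0^\infty\|G(t)\|^2dt .
\]
So it suffices to bound
\[
\int_0^\infty dt\int dx\,\Big\|F_2(x)\int v(x,y)F_3(y)F_4(y)\,dy\,\Psi\Big\|^2 .
\]
Here each $F_i$ is either an annihilator or a vector, and at least one is an annihilator.

Suppose that $F_3$ or $F_4$ is a vector. Then the $y$-integral is a contraction on $L^2(dy)$ and produces $v(x,y)^2$. We let one annihilator act on $\Psi$ and bound the other factor by $n(t)$. The result is at most $C\ln^2Z\,\Tr(P_*+Q_*)\gamma'\le C\ln^2Z\;T/E_*$.

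Otherwise both are annihilators. The dyadic splitting used for \eqref{eq:B} gives $\int\|F_3(y)F_4(y)\Psi\|^2dy\lesssim T\ln Z$, where $y$ ranges over the support of $v$. By Young's inequality the result is at most $CR^2T\ln^2Z$.

The last claim follows from \eqref{eq:Sj} and the Schwarz inequality.
\end{proof}

\begin{lemma}[Second-order energy]\label{le:E2}
$E_2=c^{\rm corr}Z+o(Z)$.
\end{lemma}

\begin{proof}
For $\mathcal B\subset\cA$ let $[\mathcal B]=\|\frac12\bT^{-1/2}\int_{\mathcal B}B_\chi^{*2}\Omega\,d\nu\|$, so that $E_2=[\cA]^2$. With $P_t=e^{-t|h|}P_*$ and $Q_t=e^{-t|h|}Q_*$,
\begin{equation}\label{eq:E2}
[\mathcal B]^2=\frac12\int_0^\infty dt\iint_{\mathcal B^2}\Big[(\Tr\chi Q_t\chi'P_t)^2-\Tr\big((\chi Q_t\chi'P_t)^2\big)\Big]d\nu\,d\nu' .
\end{equation}
After the $\nu$-integrations, the first term is the squared norm of a function of four variables. The second is the scalar product of this function with a permuted copy, so it is not larger in modulus.

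1. Consider a cell $\mathcal B$ on which $r$ and $s=|z|+r$ vary by a factor of $2$. Put $m_t=\min(k_s^2,1/t)$. By Lemma~\ref{le:apriori}, $\Tr\chi P_t\lesssim r^2m_t$ and $\Tr\chi Q_t\lesssim r^2/t$.

The kernel $\Tr\chi Q_t\chi'P_t$ defines a positive operator on $L^2(\mathcal B,\nu)$. Its norm is $O(rm_t)$, because $\Tr\bar fQ_tfP_t\le\int|f|^2\rho_{P_t}$. By Lemma~\ref{le:apriori}(iv), its diagonal is at most $C\min(rk_s,r^2m_t,r^4m_t/t)$. Since $\nu(\mathcal B)\lesssim s^2r^{-3}$,
\[
[\mathcal B]^2\lesssim s^2\int_0^\infty m_t\min\Big(\frac{k_s}r,m_t,\frac{r^2m_t}t\Big)dt\lesssim Z\min\Big(s,\frac1s\Big)\min\Big(rk_s,\frac1{rk_s}\Big)^{1/2}.
\]
The square roots of these bounds are summable over all cells. By the triangle inequality we may therefore replace $\cA$ by
\[
\mathcal B_\Lambda=\{\Lambda^{-1}<|z|<\Lambda,\ \Lambda^{-1}<Z^{1/2}r<\Lambda\},
\]
and let $\Lambda\to\infty$ after $Z\to\infty$.

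2. Fix $z$, and rescale lengths around $z$ by $Z^{1/2}$ and the variable $t$ by $Z$. The measures in \eqref{eq:E2} produce a factor $Z$. With $\Xi=Q_t\chi P_t$, the $\nu'$-integral equals
\[
\iint v_\Lambda(x,y)\big[\Xi(x,x)\Xi(y,y)-\Xi(x,y)\Xi(y,x)\big]dx\,dy .
\]
Here $v_\Lambda$ is the rescaled kernel $\int_{\mathcal B_\Lambda}\chi'(x)\chi'(y)\,d\nu'$. It converges boundedly to the part $\Lambda^{-1}<r<\Lambda$ of \eqref{eq:FL}. The expression is continuous in the trace norm of $\Xi$. By the bounds of Step 1 it is at most $C_\Lambda\min(1,t^{-2})$.

The rescaled operator $h$ converges to $-\frac12\Delta-V(z)$ on $C_c^\infty$, hence in the strong resolvent sense. The limit has no eigenvalue at $0$. So $(h+i)P_t$, $(h+i)Q_t$ and their adjoints converge strongly. With a cutoff $\vartheta$ equal to $1$ on $\supp\chi$,
\[
\chi^{1/2}(h+i)^{-1}=\chi^{1/2}(1-\Delta)^{-1}\cdot(1-\Delta)\vartheta(h+i)^{-1}.
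\]
The first factor is a fixed Hilbert-Schmidt operator. The second is uniformly bounded, and its adjoint converges strongly. Hence $\chi^{1/2}P_t$ and $\chi^{1/2}Q_t$ converge in Hilbert-Schmidt norm, and $\Xi$ converges in trace norm.

3. Let $\hat v_\Lambda$ be the Fourier transform of the limiting kernel. Dominated convergence shows that $[\mathcal B_\Lambda]^2/Z$ tends to
\[
\int_{\Lambda^{-1}<|z|<\Lambda}dz\ \frac12\int\frac{dp\,dp'\,dq}{(2\pi)^6}\,\frac{\hat v_\Lambda(q)\big(\hat v_\Lambda(q)-\hat v_\Lambda(q+p-p')\big)}{q\cdot(q+p-p')},
\]
where $|p|,|p'|<\sqrt{2V(z)}<|p+q|,|p'-q|$. As $\Lambda\to\infty$, $\hat v_\Lambda$ increases to $2\pi/|q|$. Apply monotone convergence to the two terms separately; both limits are finite by Step 1. The result is $c^{\rm corr}\int V/2\pi=c^{\rm corr}$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

Let $\mathcal D=\{r<R\}\setminus\cA$, and put $u=\int_{\mathcal D}\chi\,(\int\chi\rho)\,d\nu$. By Lemma~\ref{le:apriori}(iii), $u\lesssim Z^{-2}+Rk^21_{|x|\ge\ell/2}$. Hence
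\begin{equation}\label{eq:u}
\|u\|_\infty\lesssim Z^{1/20},\qquad\int u\rho\lesssim Z^{4/5}.
\end{equation}

\subsection{Lower Bound}

We bound the last two terms of \eqref{eq:H} separately on $\mathcal D$, on $\{r\ge R\}$ and on $\cA$.

On $\mathcal D$ we use the identity
\begin{align*}
\tfrac12\ev{\wick{X(\chi)^2}}={}&\Big\langle\sum_{i<j}\chi(x_i)\chi(x_j)\Big\rangle+\tfrac12\big[(\Tr\chi P)^2-\Tr\chi P\chi P\big]\\
&+\Tr\chi P\chi\gamma-\Tr\chi P\,\Tr\chi\gamma .
\end{align*}
Only the last term is negative. Its integral is $-\int u\rho_\Psi$, which is small by \eqref{eq:u} and Lemma~\ref{le:exc}(i).

For $r\ge R$, \eqref{eq:wick} gives
\[
\ev{\wick{X(\chi)^2}}\ge(\Tr\chi\Gamma)^2-\|Q\chi P\|_2^2-\Tr\Gamma\chi(Q-P)\chi .
\]
The integral of the second term is bounded in \eqref{eq:large}. That of the third is $O(R^{-1}\|\Gamma\|_1)$. We combine the first with the linear term in \eqref{eq:H}, complete the square, and use \eqref{eq:Dlarge}.

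On $\cA$ we use Lemma~\ref{le:two}. Together with Lemma~\ref{le:Y} this yields
\begin{equation}\label{eq:lower}
\ev{H_{N,Z}}\ge\mathcal E^\HF(P)+T+2\re\ev\cW+\frac12\int_{r\ge R}\Big(\int\chi(\rho_\Psi-\rho_*)\Big)^2d\nu-o(1)(Z+T).
\end{equation}
By Lemmas~\ref{le:cubic} and~\ref{le:E2},
\begin{equation}\label{eq:lower2}
(1-o(1))T+2\re\ev\cW\ge(1-o(1))T-2\sqrt{TE_2}\ge-c^{\rm corr}Z-o(Z).
\end{equation}
Thus $E(N,Z)\ge\mathcal E^\HF(P)-c^{\rm corr}Z-o(Z)$.

\subsection{Upper Bound}

Both $E$ and $E^\HF$ are nonincreasing in $N$, and $\Tr P\le N$ by Theorem~\ref{thm:semi}. So we may use trial states with $\Tr P$ electrons.

1. For $1\le\lambda\le2$, let $\Psi_\lambda$ be the normalization of $e^{-\lambda S^*}\Omega$. The series terminates, because $P$ has finite rank. All excitations lie in the range of $P_*+Q_*$. Since $S_j^*$ commutes with $S^*$,
\[
c_j\Psi_\lambda=-\lambda S_j^*\Psi_\lambda .
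\]
By Lemma~\ref{le:cubic}, $\ev\bT_\lambda=\lambda^2(E_2+o(1)\ev\bT_\lambda)$. For $\Psi=\Psi_1$, \eqref{eq:Sj} gives $\ev\cW=-T$. Hence
\begin{equation}\label{eq:trial}
T=c^{\rm corr}Z+o(Z),\qquad T+2\re\ev\cW=-c^{\rm corr}Z+o(Z).
\end{equation}

2. We have $\ev\cN_\lambda\le\ev\bT_\lambda/E_*\lesssim Z^\alpha$ and $\lambda\partial_\lambda\ln\|e^{-\lambda S^*}\Omega\|^2=\frac12\ev\cN_\lambda$. In the state $\Psi$, therefore,
\[
\ev{2^{\cN/2}\bT}=\ev\bT_2\,\frac{\|e^{-2S^*}\Omega\|^2}{\|e^{-S^*}\Omega\|^2}\le Ze^{CZ^\alpha}.
\]
Splitting at $\cN=C'Z^\alpha$ with $C'$ large, we get $\ev{\cN\bT}\lesssim Z^{1+\alpha}$.

Let $\mathcal V$ be the Coulomb repulsion among the particles plus that among the holes. The Hardy-Kato inequality $|x|^{-1}\lesssim|\nabla|$ and Lemma~\ref{le:apriori}(ii) give
\[
\ev{\mathcal V}\lesssim(Z^{1/2}/E_*)^{2/3}\ev{\cN\bT}=o(Z).
\]

3. The state $\Psi$ contains only even numbers of particle-hole pairs. So $P\gamma Q=0$ and $\|\Gamma\|_1=\ev\cN$. The fourth term of \eqref{eq:H} is thus $O(R^{-1}Z^{3/5+\alpha})$. The third is $o(Z)$ by Lemma~\ref{le:Y}.

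By the same parity, the parts of $\wick{X(\chi)^2}$ that create or annihilate one pair have zero expectation. On $\Psi$, $X(P\chi Q)$ and its square act as $B_\chi$ and $B_\chi^2$. Dropping the attraction between particles and holes, we get
\[
\frac12\int\ev{\wick{X(\chi)^2}}\,d\nu\le\int\big(\re\ev{B_\chi^2}+\|B_\chi\Psi\|^2\big)d\nu+\ev{\mathcal V}.
\]
By Lemma~\ref{le:two}, the integral over $\cA$ is $2\re\ev\cW+o(Z)$. For $r\ge R$ the integrand is at most $C\|Q\chi P\|_2^2\ev{\cN+1}$, so \eqref{eq:large} gives $O(Z^{4/5+\alpha})$. On $\mathcal D$ we bound the hole operators by $\sqrt\rho$ and use the Schwarz inequality. This gives at most
\[
C\Big(\ev{\mathcal V}\int u\rho\Big)^{1/2}+\|u\|_\infty\ev\cN=o(Z).
\]
With \eqref{eq:trial} and the lower bound we arrive at
\begin{equation}\label{eq:final}
E(N,Z)=\mathcal E^\HF(P)-c^{\rm corr}Z+o(Z).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
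Combine \eqref{eq:final} with Theorem~\ref{thm:semi}. Comparison with \eqref{eq:NPS} shows that $c_2=E^{\rm TF}(1)+\frac12c^\Hy$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
We have $E^\HF(N,Z)\le\mathcal E^\HF(P)$. For the converse, let $\Psi$ be a Slater determinant and put $g=Q_*\gamma P_*$. By Wick's theorem, $\ev{B_\chi^2}=\ev{B_\chi}^2-\Tr\chi g\chi g$. The integral of the first term over $\cA$ is small by Lemma~\ref{le:two}. The integral of the second is bounded by
\[
\iint\frac{|g(x,y)|^2}{|x-y|}\lesssim\Tr|\nabla|Q_*\gamma Q_*\lesssim(Z^{1/2}/E_*)^{2/3}T .
\]
So $\ev\cW$ is small, and \eqref{eq:lower} gives $E^\HF(N,Z)\ge\mathcal E^\HF(P)-o(Z)$. Now use \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $g=\rho_\Psi-\rho_*$. By \eqref{eq:lower}, \eqref{eq:lower2} and \eqref{eq:final}, $\int\hat v_>|\hat g|^2=o(Z)$. For $|q|\le1/R$ we have $\hat v_>(q)\gtrsim1/|q|$, so these frequencies contribute $o(Z^{1/2})$ to $\int fg$. The others contribute $o(1)$, because $|\hat g|\lesssim Z$ and $\hat f$ decreases rapidly.
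\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{le:helm}]
Take $y=0$, and let $\mathcal R$ be $\kappa$ times the right side. Replace $v$ by its product with a cutoff that equals $1$ on $B(0,\varrho/2)$ and is supported in $B(0,3\varrho/4)$. Put $g=-(\Delta+n)v$ for the new $v$. Caccioppoli's inequality gives
\[
\varrho\|g\|^2+\varrho^{-1}\big(\|\nabla v\|^2+\kappa^2\|v\|^2\big)\lesssim\mathcal R .
\]
Let $r\ge C_0/\kappa$ and $\omega=(r^2+|x|^2)^{1/2}$. The Morawetz identity reads
\[
\re\ev{\nabla\omega\cdot\nabla v+\tfrac12v\Delta\omega,g}=\int\nabla\bar v\cdot(\nabla^2\omega)\nabla v-\frac14\int|v|^2\Delta^2\omega+\frac12\int|v|^2\nabla\omega\cdot\nabla n .
\]
Here $\nabla^2\omega\ge r^2\omega^{-3}$, $|\Delta\omega|\lesssim\kappa$ and $|\Delta^2\omega|\lesssim\omega^{-3}$. With $m=\sup_{r\ge C_0/\kappa}r^{-1}\int_{B(0,r)}|v|^2$ we obtain
\[
r^{-1}\int_{B(0,2r)}|\nabla v|^2\lesssim\mathcal R+r^{-2}m .
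\]
Testing the equation with $\theta_r^2\bar v$ gives
\[
\kappa^2\int_{B(0,r)}|v|^2\lesssim\int_{B(0,2r)}\big(|\nabla v|^2+r^{-2}|v|^2\big)+\kappa^{-2}\|g\|^2 .
\]
Thus $\kappa^2m\lesssim\mathcal R+C_0^{-2}\kappa^2m$, and for large $C_0$ we get $\kappa^2m\lesssim\mathcal R$. The elliptic estimate on $B(0,2C_0/\kappa)$ now gives $|v|^2\lesssim\mathcal R/\kappa$ on $B(0,C_0/\kappa)$. This covers $v(0)$ and the smaller values of $r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:24}]
Let $P_n$ project onto the hydrogen level $-1/2\tau^2$, where $\tau=n+\frac12$. The substitution $x=\tau w^2/2$ maps its range onto the level $2n$ of the oscillator $\frac12(-\Delta+|w|^2)$. On that level the compression of $|w|^2$ is the constant $2\tau$.

Let $\Pi_j$ be the oscillator projections, and put $q=(1-\beta)/(1+\beta)$. Mehler's formula gives
\[
\sum_jz^j\Tr e^{-\beta|w|^2}\Pi_j=\frac1{(1-z)(1+\beta)(1-qz)},\qquad\text{so}\quad\Tr e^{-\beta|w|^2}\Pi_j=\frac{1-q^{j+1}}{2\beta}.
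\]
Take $\beta=\lambda\tau/2$ and $y=4\tau\beta=2\lambda\tau^2$. The Jacobian $|w|^2$ acts as $-\partial_\beta$, and we get
\[
\Tr e^{-\lambda|x|}P_n=-\frac1{2\tau}\,\partial_\beta\frac{1-q^{2\tau}}{2\beta}=4\tau\Big[\frac{1-q^{2\tau}}{y^2}-\frac{q^{2\tau}}{y(1-\beta^2)}\Big].
\]
For $\beta\le\frac12$ we have $q^{2\tau}=e^{-y}\big(1-y\beta^2/3+O((y+y^2)\beta^4)\big)$, where $\beta^2=\lambda y/8$. For $\beta\ge\frac12$ we have $|q|^{2\tau-1}\le e^{-c/\lambda}$. Up to errors whose sum over $n$ tends to $0$, the trace is therefore
\[
4\tau\Big[g(y)+\frac\lambda{24}(y-2)e^{-y}\Big],\qquad g(y)=\frac{1-(1+y)e^{-y}}{y^2}.
\]
Here $g(0)=\frac12$ and $\int_0^\infty g=1$. By the Euler-Maclaurin formula for midpoints, the first term sums to $\lambda^{-1}+\frac1{12}+o(1)$. The second is a Riemann sum for $\frac1{24}\int_0^\infty(y-2)e^{-y}dy=-\frac1{24}$. It remains to subtract $\int e^{-\lambda|x|}(2\pi|x|)^{-1}dx=\lambda^{-1}$.
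\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:TF}]
1. By the formula for the Poisson kernel, $V/2\pi$ is the kernel of $\int_0^\infty e^{-t}e^{-t|\nabla|}dt=(1+|\nabla|)^{-1}$. Also $(2\pi|x|)^{-1}$ is the kernel of $|\nabla|^{-1}$. This gives the identities in (i).

The bounds on $V$ follow from its definition and from
\[
V=\frac1r-\int_0^\infty\frac{e^{-t}\,dt}{\sqrt{r^2+t^2}}=\frac1r-\frac\pi2\big(\mathbf H_0(r)-Y_0(r)\big),
\]
with the Struve and Bessel functions $\mathbf H_0$ and $Y_0$. They imply that $V*\phi$ is bounded.

Each $(r\partial_r)^nV_1$ is a finite sum of convolutions $f*g$ with $g=(r\partial_r)^j\phi$. Here $f$ is a radial measure of total mass zero, equal to a multiple of $\delta_0$ plus a function of size $O(V)$. For large $|x|$ write $f*g(x)=\int(g(x-y)-g(x))f(dy)$. On $|y|\le|x|/2$ we expand to second order, and the linear term vanishes by symmetry. Elsewhere we take absolute values. Both parts are $O(|x|^{-5/2})$. This proves (ii).

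2. Let $F(t)=r^2V$ at $r=e^t$. Then
\[
F(t)=\int_\R e^{u-e^u}\,\frac{e^{u-t}}{(1+e^{2(u-t)})^{3/2}}\,du .
\]
This is a convolution of log-concave functions, so it is log-concave. It is also analytic and tends to $0$ at $\pm\infty$. Hence it has exactly one critical point, a maximum with value $y_0$.

Consider a zero energy orbit with angular momentum $\pm\sqrt{2y}$, where $0<y<y_0$. During one radial period it turns by the angle
\[
\Theta(y)=2\sqrt y\int_{F>y}(F(t)-y)^{-1/2}dt .
\]
The orbit is periodic only if $\Theta(y)\in2\pi\mathbb Q$. The function $\Theta$ is analytic, and each level set of the angular momentum has Liouville measure zero. So it suffices to show that $\Theta$ is not constant.

If it were, Abel's inversion formula would give, with constants $a_1,a_2$,
\[
|\{F>y\}|=\frac\Theta{2\pi}\int_y^{y_0}\frac{d\lambda}{\sqrt{\lambda(\lambda-y)}}=\frac\Theta\pi\operatorname{arcosh}\sqrt{y_0/y}=a_1\ln y+a_2+O(y).
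\]
However, $F=r+r^2\ln r+O(r^2)$ for small $r$, and $F=r^{-1}+O(r^{-3})$ for large $r$. Therefore
\[
|\{F>y\}|=-2\ln y+y\ln y+O(y)\qquad(y\to0).
\]
The term $y\ln y$ gives a contradiction.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ba} V. Bach, Error bound for the Hartree-Fock energy of atoms and molecules, Commun. Math. Phys. 147 (1992), 527--548.
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta and B. Schlein, Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit, arXiv:2610.25262.
\bibitem{BNPSS} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Correlation energy of a weakly interacting Fermi gas, Invent. Math. 225 (2021), 885--979.
\bibitem{BCGP} K. Burke, A. Cancio, T. Gould and S. Pittalis, Locality of correlation in density functional theory, arXiv:1602.08546.
\bibitem{CL} G. Casadei and S. Lill, The ground state energy of a mean-field Fermi gas in two dimensions, arXiv:2601.00750.
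\bibitem{CHN} M. R. Christiansen, C. Hainzl and P. T. Nam, The correlation energy of the electron gas in the mean-field regime, arXiv:2405.01386.
\bibitem{DS} M. Dimassi and J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.
\bibitem{DG} J. J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, Invent. Math. 29 (1975), 39--79.
\bibitem{FL} C. Fefferman and R. de la Llave, Relativistic stability of matter I, Rev. Mat. Iberoam. 2 (1986), 119--213.
\bibitem{FS93} C. Fefferman and L. Seco, Aperiodicity of the Hamiltonian flow in the Thomas-Fermi potential, Rev. Mat. Iberoam. 9 (1993), 409--551.
\bibitem{FS94} C. Fefferman and L. Seco, On the Dirac and Schwinger corrections to the ground-state energy of an atom, Adv. Math. 107 (1994), 1--185.
\bibitem{Fu} D. Fujiwara, Remarks on convergence of the Feynman path integrals, Duke Math. J. 47 (1980), 559--600.
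\bibitem{GHNS} E. L. Giacomelli, C. Hainzl, P. T. Nam and R. Seiringer, The Huang-Yang conjecture for the low-density Fermi gas, preprint, 2025.
\bibitem{GS} G. M. Graf and J. P. Solovej, A correlation estimate with applications to quantum systems with Coulomb interactions, Rev. Math. Phys. 6 (1994), 977--997.
\bibitem{HPR} C. Hainzl, M. Porta and F. Rexze, On the correlation energy of interacting fermionic systems in the mean-field regime, arXiv:1806.11411.
\bibitem{Iv} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998; see also arXiv:1210.1132.
\bibitem{IS} V. Ivrii and I. M. Sigal, Asymptotics of the ground state energies of large Coulomb systems, Ann. of Math. 138 (1993), 243--335.
\bibitem{KR} H. Kunz and R. Rueedi, Atoms and quantum dots with a large number of electrons: the ground state energy, arXiv:0912.4463.
\bibitem{LG} P.-F. Loos and P. M. W. Gill, Exact energy of the spin-polarized two-dimensional electron gas at high density, Phys. Rev. B 83 (2011), 233102.
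\bibitem{NPS} P. T. Nam, F. Portmann and J. P. Solovej, Asymptotics for two-dimensional atoms, arXiv:1102.4229.
\bibitem{PV} B. Perthame and L. Vega, Morrey-Campanato estimates for Helmholtz equations, J. Funct. Anal. 164 (1999), 340--355.
\bibitem{RK} A. K. Rajagopal and J. C. Kimball, Correlations in a two-dimensional electron system, Phys. Rev. B 15 (1977), 2819.
\bibitem{So} A. V. Sobolev, Quasi-classical asymptotics of local Riesz means for the Schr\"odinger operator in a moderate magnetic field, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 62 (1995), 325--360.
\bibitem{SS} J. P. Solovej and W. L. Spitzer, A new coherent states approach to semiclassics which gives Scott's correction, Commun. Math. Phys. 241 (2003), 383--420.
\bibitem{St} F. Stern, Polarizability of a two-dimensional electron gas, Phys. Rev. Lett. 18 (1967), 546.
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.
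\end{thebibliography}

\end{document}
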